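\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}

\begin{document}
\title{The Capacity Region of the Cognitive Z-interference Channel with One
Deterministic Component Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Liu, Mari\'c, Goldsmith and Shamai found the capacity region of the discrete
memoryless cognitive Z-interference channel when the interference-free link is a
one-to-one function. We show that no computable formula survives the removal of
this hypothesis. If the link is a function that is at most $m$-to-one, their
formula gives the sum capacity to within $\log m$ bits, and we prove that no
algorithm attains a computable error bound $o(\log m)$. In particular, no
algorithm approximates the sum capacity to within one bit. The same construction
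shows that no algorithm approximates the sum capacity of the two-receiver
discrete memoryless broadcast channel to within one bit. To obtain these
results, we give nearly matching bounds on capacity in terms of the parallel
repetition exponent of a two-prover game, and then prove that this exponent is
not computable.
\end{abstract}

\noindent{\em Index terms:} Cognitive interference channel, Z-interference
channel, broadcast channel, capacity region, computability, parallel repetition

\section{Introduction}
In the cognitive interference channel \cite{DMT}, one of two transmitters knows
both messages. This knowledge often makes the capacity problem easier. The
capacity region is known in certain weak and strong interference regimes
\cite{WVA,MYK}, and whenever the output of the cognitive receiver is a function
of the two inputs \cite{RTD}.

The cognitive Z-interference channel (ZIC) is among the simplest remaining cases.
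Here the non-cognitive pair has a link of its own, and its codeword interferes
with the cognitive pair. Liu, Mari\'c, Goldsmith and Shamai \cite{LMGS,LMGS2}
showed that superposition coding combined with Gel'fand-Pinsker (GP) coding
\cite{GP} achieves capacity if this link is deterministic and one-to-one. For
other links their inner and outer bounds differ in a single term, and one would
like to know what the correct formula is.

The two-receiver broadcast channel is in a similar position. Marton's inner bound
\cite{Marton} is tight if one output is deterministic, but Huang, Liu and Liu
\cite{HLL} recently showed that it is not tight in general. Salek and Smith
\cite{SS} characterized the capacity region using auxiliary random variables of
unbounded cardinality. They left open whether the cardinality needed for a given
accuracy can be bounded effectively. Such a bound would give a computable
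characterization, which is the usual requirement on a single-letter formula
\cite{Korner}.

In this paper we show that neither channel has a computable characterization. For
the cognitive ZIC this is so even if the interference-free link remains
deterministic and only its invertibility is dropped. When the link is at most
$m$-to-one, the formula of \cite{LMGS} is accurate to $\log m$ bits, and no
algorithm has a computable error bound of smaller order.

Uncomputability is known for several models with separate encoders. Li \cite{Li}
proved that network coding is undecidable, and Wydaeghe \cite{Wyd} constructed a
Gaussian relay network with noncomputable capacity. The results closest to ours,
which we cite from the account in \cite[Section 1]{Wyd}, concern channels without
cognition. Peng ruled out approximation to within one bit for the relay channel
and the one-sided interference channel, and a single deterministic two-user
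interference channel can have a noncomputable sum capacity. Such results do not
carry over to an encoder that knows both messages. Indeed, deterministic
cognitive channels and deterministic broadcast channels have single-letter
capacity regions \cite{RTD,Marton}.

Our proof has two parts. First, from any two-prover game with independent uniform
questions we build a channel whose sum capacity determines, to any desired
accuracy, the rate at which the value of the game decays under parallel
repetition. Second, we construct games in which every nearly optimal strategy
arranges the repeated rounds into a finite graph. The starting point is an idea
of Feige and Verbitsky \cite{FV}: a prover can copy the questions of other rounds
into its answer, so that several rounds are won by a single lucky event. Our main
technical result, Lemma~\ref{rigid}, shows that for a suitable winning condition
nothing other than copying does as well. We then apply the theorem of Bowen,
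Chapman, Lubotzky and Vidick \cite{BCLV,BCV} that local statistics of finite
permutation actions cannot be optimized by an algorithm.

\section{System Model}
All alphabets are finite, logarithms are to base two, $h_2$ is the binary entropy
function, and $[n]=\{1,\dots,n\}$. Constants implied by $O(\cdot)$ are absolute.

A cognitive ZIC is given by $p(y_1|x_1,x_2)$ and $p(y_2|x_2)$. The messages $W_1$
and $W_2$ are independent and uniform. The codeword $X_2^n$ is a function of
$W_2$, the codeword $X_1^n$ is a function of $(W_1,W_2)$, and Receiver $j$
decodes $W_j$ from $Y_j^n$. The capacity region is the closure of the set of rate
pairs achievable with vanishing average error probability. The sum capacity is
the largest $R_1+R_2$ in this region. The channel has \emph{one deterministic
component} if $Y_2=f(X_2)$, and we then put $m=\max_y|f^{-1}(y)|$. For a
broadcast channel the definitions are the same, with a single input that depends
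on both messages.

By \cite[Theorem 2]{LMGS}, the nonnegative rate pairs satisfying
\begin{align}
R_1&\le I(U;Y_1|V)-I(U;X_2|V),\label{in1}\\
R_2&\le I(X_2;Y_2|V)+\min\{I(V;Y_1),I(V;Y_2)\}\label{in2}
\end{align}
for some $p(v,u,x_2)p(x_1|u,x_2)$ lie in the capacity region of the cognitive
ZIC. By \cite[Theorem 3]{LMGS}, they form the whole region when the link is
deterministic with $m=1$.

An algorithm receives a channel as a table of rational transition probabilities
and must halt with a rational output. Its running time is not restricted.

\subsection{Games}
A \emph{game} consists of move sets $\mathcal A,\mathcal B$, surjections
$s:\mathcal A\to\mathcal S$ and $t:\mathcal B\to\mathcal T$ onto question sets,
and a cost $c:\mathcal A\times\mathcal B\to[0,\infty]$. A move stands for a
question together with an answer. In the $n$-fold game the questions $S^n,T^n$
are independent and uniform. The first prover chooses $A^n$ as a function of
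$S^n$, subject to $s(A_i)=S_i$. The second chooses $B^n$ as a function of $T^n$,
subject to $t(B_i)=T_i$. Define
\begin{align}
\omega_n=\max\ \E\,2^{-\sum_i c(A_i,B_i)},\qquad
\gamma=\inf_{n\ge1}\Big(-\frac1n\log\omega_n\Big),
\end{align}
where the maximum is over strategies. Private randomness does not increase it. We
call $\gamma$ the \emph{exponent} of the game. If $c$ takes only the values $0$
and $\infty$, then $\omega_n$ is the largest probability of winning all $n$
rounds.

\subsection{The channels of a game}
Suppose that the costs are finite and rational. Choose a positive integer
$k\ge2\max c$ and a prime $q\ge\max\{|\mathcal A|,|\mathcal B|\}$, and identify
$\mathcal A$ and $\mathcal B$ with subsets of $\mathbb F_q$. The cognitive ZIC of
the game has inputs
$X_1=(A,P,Q)\in\mathcal A\times\mathbb F_q\times\{0,1\}^k$ and
$X_2=B\in\mathcal B$, and outputs
\begin{align}
Y_1=\big(s(A),\,Z,\,P+ZA,\,\tilde Q\big),\qquad Y_2=t(B).\label{czic}
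\end{align}
Here $Z$ is uniform on $\mathbb F_q$ and independent of the inputs. Independently
of $Z$, the symbol $\tilde Q$ is an erasure with probability $c(A,B)/k$ and
equals $Q$ otherwise.

The broadcast channel of the game has input $(A,P,Q,B,P')$, where
$P'\in\mathbb F_q$. Its first output is $Y_1$ as above. Its second output is
$Y_2=(t(B),Z',P'+Z'B)$, with another independent uniform $Z'$.

Denote the two sum capacities by $C_{\rm Z}$ and $C_{\rm BC}$, and put
\begin{align}
C_*=k+\log(q|\mathcal S||\mathcal T|),\qquad
\rho=h_2\Big(\frac{\max c}{k}\Big)+\log\Big(1+\frac{|\mathcal A|}{q}\Big)
+\log\Big(1+\frac{|\mathcal B|}{q}\Big).
\end{align}
We can make $\rho$ as small as we wish by increasing $k$ and $q$.

\section{Converse}
The random coefficient $Z$ in (\ref{czic}) limits what can be gained from knowing
both messages. If the input $A^n$ varies while $W_1$ is fixed, then almost all of
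the entropy of this variation reaches Receiver 1 as noise.

\begin{theorem}\label{conv}
For every game with finite rational costs,
\[
C_{\rm Z}\le C_*-\gamma+\rho,\qquad C_{\rm BC}\le C_*+\log q-\gamma+\rho .
\]
\end{theorem}
\begin{IEEEproof}See Section~\ref{pconv}.\end{IEEEproof}

\section{Achievability}
Applying GP coding, or Marton coding, to blocks of channel uses meets these
bounds up to $\rho$.

\begin{theorem}\label{ach}
For every game with finite rational costs,
\[
C_{\rm Z}\ge C_*-\gamma,\qquad C_{\rm BC}\ge C_*+\log q-\gamma .
\]
\end{theorem}
\begin{IEEEproof}See Section~\ref{pach}.\end{IEEEproof}

\section{Uncomputability of the Capacity Region}
It remains to study the exponent. Let $\Omega$ be the set of elements of length
at most $r$ in the free group on $d$ generators, where $d,r\ge1$. A \emph{test}
is a function $\mathsf D$ from the subsets of $\Omega$ to $[0,1]\cap\mathbb Q$.
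Any $d$ permutations of $[n]$ define a right action $(i,w)\mapsto iw$ of the free
group. The \emph{sofic value} of the test is
\begin{align}
\val(\mathsf D)=\sup\ \frac1n\sum_{i=1}^n\mathsf D(\{w\in\Omega:iw=i\}),
\end{align}
where the supremum is over all $n$ and all such actions. A subgroup test in the
sense of \cite{BCLV} takes this form after averaging over its challenges. We use
the following result.

\medskip\noindent
{\bf Undecidability of the sofic value} \cite{BCLV,BCV}{\bf:} \emph{There is no
algorithm that, given a test $\mathsf D$ and a rational $\theta>0$, returns a
number within $\theta$ of $\val(\mathsf D)$.}
\medskip

\begin{theorem}\label{game}
Given a test $\mathsf D$ and a rational $\theta>0$, one can compute a game with
finite rational costs and a rational $\epsilon>0$ such that
\[
\big|\gamma-d-\epsilon(1-\val(\mathsf D))\big|\le\epsilon\theta .
\]
Hence no algorithm approximates the exponent of every such game to a prescribed
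accuracy.
\end{theorem}
\begin{IEEEproof}See Sections~\ref{prel}--\ref{pgame}.\end{IEEEproof}

Our main results follow from Theorems~\ref{conv}--\ref{game}. Let $\psi$ be any
computable function from the positive integers to the positive rationals with
$\psi(m)=o(\log m)$. An example is $\psi\equiv1$.

\begin{theorem}\label{main}
Consider cognitive ZICs with one deterministic component.
\begin{enumerate}
\item[(a)] Let $C_0$ be the largest sum rate in (\ref{in1})--(\ref{in2}) when
$Y_2$ is replaced by $X_2$. The sum capacity lies between $C_0-\log m$ and $C_0$.
\item[(b)] No algorithm returns, for every such channel, a number within
$\psi(m)$ bits of its sum capacity.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{bc}
No algorithm returns, for every two-receiver discrete memoryless broadcast
channel, a number within $\psi(|\mathcal X|)$ bits of its sum capacity, where
$\mathcal X$ is the input alphabet.
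\end{theorem}
\begin{IEEEproof}Both theorems are proved in Section~\ref{pmain}.\end{IEEEproof}

\noindent{\bf Remark:} Part (a) of Theorem~\ref{main} is a direct consequence of
\cite{LMGS}. We include it because it shows that $o(\log m)$ in part (b) cannot
be replaced by $O(\log m)$. The noise at Receiver 1 is also necessary, by the
capacity result of \cite{RTD}.

\section{Discussion}
A fixed continuous expression in entropies, maximized over auxiliary random
variables with computable cardinality bounds, can be evaluated to any accuracy by
searching a fine grid. By Theorems~\ref{main} and \ref{bc}, every such expression
differs from the sum capacity by arbitrarily many bits on suitable channels. This
applies to both bounds of \cite{LMGS}, whose auxiliary alphabets are bounded by
the usual support lemma. It also applies to their $n$-letter extensions, for any
$n$ that can be computed from the channel. For the broadcast channel, the
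effective cardinality bound asked for in \cite{SS} does not exist.

In \cite{LMGS}, the largest rate $C(R_2)$ of the cognitive pair at a given $R_2$
is interpreted as the capacity of a generalized GP problem, in which the set of
state sequences may be designed. The function $C(R_2)$ is nonincreasing, so its
values on a grid approximate the sum capacity. This problem therefore becomes
uncomputable once the state sequences must remain distinguishable after a
function $f$ is applied to each symbol.

The failure of the single-letter inner bounds can also be seen without
\cite{BCLV,BCV}, from a strategy for two rounds.

\begin{theorem}\label{gap}
For every $\theta>0$ there is a cognitive ZIC with one deterministic component
whose sum capacity exceeds the largest sum rate in (\ref{in1})--(\ref{in2}) by at
least $\frac12-\theta$. There is also a broadcast channel whose sum capacity
exceeds Marton's sum rate by at least $\frac12-\theta$.
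\end{theorem}
\begin{IEEEproof}See Section~\ref{pgap}.\end{IEEEproof}

\noindent{\bf Remark:} Our uncomputability results concern one algorithm for all
channels, and the alphabets in the reduction grow with the test and the accuracy.
We do not obtain a single channel whose sum capacity is a noncomputable real
number. Nor do we decide whether the sum capacity can be computed to arbitrary
accuracy when $m\ge2$ is fixed.

\section{Proofs}
We repeatedly use the variational inequality
\begin{align}
D(\mathsf P\|\mathsf Q)\ge\E_{\mathsf P}\log g-\log\E_{\mathsf Q}\,g,
\qquad g\ge0.\label{dv}
\end{align}

\subsection{Proof of Theorem \ref{conv}}\label{pconv}
For any joint distribution of $(A^n,B^n)$, put $S_i=s(A_i)$, $T_i=t(B_i)$, and
\[
\Delta=n\log(|\mathcal S||\mathcal T|)-H(S^n)-H(T^n),\qquad
\bar c=\E\sum_ic(A_i,B_i).
\]

\begin{lemma}\label{var}
If $\omega_n>0$, then $-\log\omega_n=\min\{\Delta+I(A^n;B^n)+\bar c\}$, where the
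minimum is over all joint distributions of $(A^n,B^n)$.
\end{lemma}
\begin{IEEEproof}
Given a joint distribution $\mathsf P$, let $\mathsf Q$ be the distribution of
the moves when the provers answer independent uniform questions using
$\mathsf P(a^n|s^n)$ and $\mathsf P(b^n|t^n)$. They make arbitrary legal moves
where these are undefined. Then $D(\mathsf P\|\mathsf Q)=\Delta+I(A^n;B^n)$. With
$g=2^{-\sum_ic(a_i,b_i)}$, inequality (\ref{dv}) gives
$\Delta+I(A^n;B^n)+\bar c\ge-\log\omega_n$. Equality holds when $\mathsf Q$ comes
from an optimal deterministic strategy and $\mathsf P=g\mathsf Q/\omega_n$.
\end{IEEEproof}

Let $U$ be jointly distributed with the inputs of $n$ channel uses, with $U$ and
the inputs jointly independent of the channel noise. Put $O_i=P_i+Z_iA_i$. We
claim that
\begin{align}
H(O^n|Z^n,U)\ge H(A^n|U)-n\log(1+|\mathcal A|/q).\label{fade}
\end{align}
Condition on a value of $U$. We may represent $P^n$ as $\Theta(A^n)$, where the
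random function $\Theta$ is independent of $(A^n,Z^n)$. For fixed $\Theta$, two
words of $\mathcal A^n$ at Hamming distance $j$ produce the same $O^n$ with
probability at most $q^{-j}$. The expected number of words consistent with
$(O^n,Z^n,\Theta)$ is therefore at most $(1+|\mathcal A|/q)^n$. By Jensen's
inequality, $H(A^n|O^n,Z^n,\Theta)\le n\log(1+|\mathcal A|/q)$. Since
\[
H(O^n|Z^n)\ge H(O^n|Z^n,\Theta)=H(A^n)-H(A^n|O^n,Z^n,\Theta),
\]
the claim follows.

We also have $H(\tilde Q^n)\le nh_2(\max c/k)+nk-\bar c$, and
\[
I(U;Y_1^n)\le H(S^n)+n\log q-H(O^n|Z^n,U)+H(\tilde Q^n).
\]
Put $\rho_2=\log(1+|\mathcal B|/q)$ and $\rho_1=\rho-\rho_2$. Together with
(\ref{fade}), these bounds give
\begin{align}
I(U;Y_1^n)\le H(S^n)-H(A^n|U)-\bar c+n(k+\log q+\rho_1).\label{key1}
\end{align}
For the second output of the broadcast channel, the same argument gives
\begin{align}
I(U;Y_2^n)\le H(T^n)-H(B^n|U)+n(\log q+\rho_2).\label{key2}
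\end{align}

In the cognitive ZIC, $W_1$ is independent of $B^n$. Hence
\[
H(A^n|W_1)\ge I(A^n;B^n|W_1)=I(A^n,W_1;B^n)\ge I(A^n;B^n).
\]
Moreover $I(W_2;Y_2^n)\le H(T^n)$. By (\ref{key1}) and Lemma~\ref{var},
\[
I(W_1;Y_1^n)+I(W_2;Y_2^n)\le n(C_*+\rho)-\Delta-I(A^n;B^n)-\bar c
\le n(C_*-\gamma+\rho),
\]
and Fano's inequality gives the first bound. For the broadcast channel, add
(\ref{key1}) with $U=W_1$ to (\ref{key2}) with $U=W_2$. The independence of the
messages gives $H(A^n|W_1)+H(B^n|W_2)\ge I(A^n;B^n)$, and we conclude in the same
way.

\subsection{Proof of Theorem \ref{ach}}\label{pach}
Let $(A^n,B^n)$ attain the minimum in Lemma~\ref{var}. Take $P^n$ and $Q^n$
uniform and independent of each other and of $(A^n,B^n)$, and put
$U=(A^n,P^n,Q^n)$. Then $I(U;B^n)=I(A^n;B^n)\le n\log q$, and
\[
I(U;Y_1^n)\ge I(A^n,P^n;S^n,Z^n,O^n)+I(Q^n;\tilde Q^n)
=H(S^n)+n\log q+nk-\bar c .
\]
Apply (\ref{in1})--(\ref{in2}) with constant $V$ to blocks of $n$ uses. Both
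right sides are nonnegative, and their sum is at least $nC_*+\log\omega_n$.
Dividing by $n$ and taking the supremum over $n$ proves the first bound.

For the broadcast channel put $U'=(B^n,P'^n)$, with $P'^n$ independent and
uniform. Then $I(U';Y_2^n)=H(T^n)+n\log q$ and $I(U;U')=I(A^n;B^n)$. The sum rate
$I(U;Y_1^n)+I(U';Y_2^n)-I(U;U')$ per block is achievable \cite{Marton}, which
proves the second bound.

\subsection{A pseudorandom relation}\label{prel}
Fix a rational $\delta\in(0,1/100)$ and an integer $\ell\ge1000/\delta^2$. Put
\[
L=(2+\delta)\ell,\qquad M=\ell^2,\qquad M'=2^{1/\delta}M .
\]
Then $1+\log M'\le\delta\ell$. Let $\Sigma_1,\Sigma_2$ be sets of size at most
$2^L$. A nonnegative measure is \emph{spread} if its total mass is at most $1$
and each point has mass at most $1/M$.

The next lemma is the standard random construction of a two-source extractor
\cite{CG}, with a non-malleability property of the kind studied in \cite{ChG}.

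\begin{lemma}\label{ext}
One can compute $\chi:\Sigma_1\times\Sigma_2\to\{-1,1\}$ with the following
properties.
\begin{enumerate}
\item[(a)] $|\sum\mu(a)\nu(b)\chi(a,b)|\le\delta$ for all spread $\mu,\nu$.
\item[(b)] $|\sum\mu(a,a')\nu(b,b')\chi(a,b)\chi(a',b')|\le\delta$ for all
nonnegative measures $\mu$ on $\Sigma_1^2$ and $\nu$ on $\Sigma_2^2$ whose four
marginals are spread and which satisfy $\nu(b,b)=0$ for all $b$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
By bilinearity it suffices to check extreme points. In (a), these put mass $1/M$
on each of at most $M$ points. In (b), by the integrality of network flows, they
put mass $1/M$ on each edge of a bipartite matching with at most $M$ edges. In
each case there are at most $(2^{2L}+1)^{2M}\le2^{14\ell M}$ pairs $(\mu,\nu)$ to
check.

Choose the entries of $\chi$ independently and uniformly. For a fixed pair, the
sum has mean zero and depends on at most $2M^2$ entries. Each entry occurs in at
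most two terms, so changing it changes the sum by at most $4/M^2$. By McDiarmid's
inequality, the pair violates its bound with probability at most
$2e^{-\delta^2M^2/16}$. Since $\delta^2M/16\ge62\ell$, the union bound is less
than one. A suitable $\chi$ can thus be found by exhaustive search.
\end{IEEEproof}

A \emph{configuration} on $N\ge2$ slots is a jointly distributed pair
$A\in\Sigma_1^N$, $B\in\Sigma_2^N$ such that, almost surely, $\chi(A_v,B_v)=1$
for every slot $v\in[N]$. Each slot has an $\ell$-bit string $S_v$ that is a
function of $A_v$, and an $\ell$-bit string $T_v$ that is a function of $B_v$. We
write $B_K=(B_v)_{v\in K}$, and similarly for the other variables. Put
\[
\Delta_0=2N\ell-H(S)-H(T).
\]
Note that $H(T_K)\ge\ell|K|-\Delta_0$ for every $K\subseteq[N]$.

For a random variable $W$, define the following numbers in $[0,1]$:
\[
\xi_v(W)=\max\Big\{\frac{H(A_v|W)}L,\frac{H(S_v|W)}\ell\Big\},\qquad
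\zeta_v(W)=\max\Big\{\frac{H(B_v|W)}L,\frac{H(T_v|W)}\ell\Big\}.
\]
Given $W$, fewer than $M'$ values of $A_v$ have probability greater than $1/M'$.
A function of $A_v$ with at most $2^j$ values therefore has conditional entropy
at most $1+\log M'+j\Pr[p(A_v|W)\le1/M']$. The same holds for $B_v$, so
\begin{align}
\Pr[p(A_v|W)\le1/M']\ge\xi_v(W)-\delta,\qquad
\Pr[p(B_v|W)\le1/M']\ge\zeta_v(W)-\delta .\label{light}
\end{align}
We call $A_v$ \emph{light given $W$} on the larger event $p(A_v|W)\le1/M$, and
likewise for $B_v$. We also record that
\begin{align}
\sum_v\big(\ell-H(S_v|B)\big)\le N\ell-H(S|B)\le\Delta_0+I(A;B).\label{fresh}
\end{align}

\begin{lemma}\label{info}
In every configuration, the following hold for all $W$, all slots $u\ne v$ and
all $K\subseteq[N]$:
\begin{align}
I(A_v;B_v|W)&\ge\Pr[A_v,B_v\text{ both light given }W]-2\delta,\label{one}\\
I(A_u,A_v;B_u,B_v|W)&\ge1+\Pr[B_u\ne B_v]
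-2\!\!\sum_{j\in\{u,v\}}\!\!\big(2-\xi_j(W)-\zeta_j(W)\big)-14\delta,\label{two}\\
I(A;B|B_K)&\ge\frac{H(T|B_K)}L-\frac{\Delta_0+I(A;B)}\ell-4\delta N,\label{rest}\\
I(A;B)&\ge\frac N2-5\delta N-\frac{2\Delta_0}\ell .\label{half}
\end{align}
\end{lemma}
\begin{IEEEproof}
Fix a value of $W$, and let $\alpha(a)$ and $\beta(b)$ be the indicators of light
values. Apply (\ref{dv}) to the joint distribution of $(A_v,B_v)$ and the product
of its marginals, with $g=1+\alpha\beta\chi$. Under the joint distribution,
$\log g=\alpha\beta$. Under the product, $\E g\le1+\delta$ by Lemma~\ref{ext}(a).
Averaging over $W$ gives (\ref{one}).

For (\ref{two}), let $\alpha(a,a')$ indicate that both entries are light in their
respective slots, and define $\beta(b,b')$ likewise. Take
\[
g=\big(1+\alpha\beta\chi(a,b)\big)
\big(1+\alpha\beta\,1\{b\ne b'\}\chi(a',b')\big).
\]
Under the product of the distributions of $(A_u,A_v)$ and $(B_u,B_v)$,
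Lemma~\ref{ext} gives $\E g\le1+3\delta$. Under the joint distribution,
\[
\log g=\alpha\beta\,(1+1\{b\ne b'\})\ge1+1\{b\ne b'\}-2(1-\alpha\beta).
\]
Average over $W$, and use (\ref{light}) with a union bound.

By (\ref{light}) and (\ref{one}), we have
$I(A_v;B_v|W)\ge\xi_v(W)+\zeta_v(W)-1-4\delta$. Expand $I(A;B|B_K)$ by the chain
rule over the variables $B_v$, $v\notin K$. In the term for $v$, the conditioning
variable $W$ is a function of $B$. This term is thus at least
\[
H(B_v|W)/L+H(S_v|B)/\ell-1-4\delta .
\]
Summing, and using (\ref{fresh}) and $H(B|B_K)\ge H(T|B_K)$, gives (\ref{rest}).
For (\ref{half}) we may assume $I(A;B)\le N/2$, and then it follows from
(\ref{rest}) with $K=\emptyset$.
\end{IEEEproof}

\subsection{Nearly optimal configurations are matchings}\label{prigid}
One way to approach equality in (\ref{half}) is to pair the slots and repeat the
same values in both slots of each pair. The next lemma says that this is
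essentially the only way, provided that $A$ and $B$ share no common randomness.

\begin{lemma}\label{rigid}
Let $\epsilon\ge\delta$. Suppose that a configuration satisfies
\[
\Delta_0\le\epsilon N\ell,\qquad I(A;B)\le(\tfrac12+\epsilon)N,
\]
and $I(A;\beta)\le\epsilon^2$ for every binary function $\beta$ of $B$. Then
there is a nonrandom matching $\mathcal M$ on $[N]$ that leaves
$O(\epsilon^{1/4})N$ slots unmatched and satisfies
\[
\sum_{\{u,v\}\in\mathcal M}\Pr[B_u\ne B_v]=O(\epsilon^{1/4})N .
\]
\end{lemma}
\begin{IEEEproof}
We may assume $\epsilon\le1/100$. A random set of \emph{density} $x$ contains
each slot independently with probability $x$. All random sets below are
independent of $(A,B)$, and information quantities are computed for fixed sets.
The symbol $\E$ averages over the sets, and $\E_v$ averages in addition over a
uniform slot $v$. Put
\[
\phi_v(K)=1-H(B_v|B_{K\setminus v})/L\in[0,1].
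\]
We will show that most of the functions $\phi_v$ are close to the indicator that
$K$ contains one particular slot.

\emph{Step 1: A lower bound on the entropy profile.} For $K$ of density $x$, let
$\eta(x)=\E H(B_K)/(NL)$. Then $\eta'(x)=\E_v[1-\phi_v(K)]$, which is
nonincreasing in $x$. Define $F_A,F_B$ by $F_A(0)=F_B(0)=0$ and
\[
F_A'(x)=\E_v\,\xi_v(A_{K\setminus v}),\qquad
F_B'(x)=\E_v\,\zeta_v(B_{K\setminus v}).
\]
The function $F_B-\eta$ is nonnegative and nondecreasing. Averaging the
inequality $H(T)\le H(B_K)+\sum_{v\notin K}H(T_v|B_K)$ gives
\[
1-2\epsilon\le2\eta(x)+(1-x)F_B'(x).
\]
With $G_B(x)=F_B(x)-x+x^2/2+\epsilon$, it follows for $0\le x<1$ that
\begin{align}
\Big(\frac{G_B(x)}{(1-x)^2}\Big)'
=\frac{2F_B(x)+(1-x)F_B'(x)-1+2\epsilon}{(1-x)^3}
\ge2\big(F_B(x)-\eta(x)\big)\ge0.\label{ode}
\end{align}
Thus $G_B(x)/(1-x)^2$ is positive and nondecreasing. By symmetry, so is
$G_A(x)/(1-x)^2$, where $G_A(x)=F_A(x)-x+x^2/2+\epsilon$.

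\emph{Step 2: The functions $\phi_v$ are nearly Boolean.} We first show that, for
$v\notin J\cup K$,
\begin{align}
I(A_v;B_v|A_J,B_K)\ge\xi_v(A_J)\zeta_v(B_K)
-\delta I(A_v;B|A_J)-\delta I(B_v;A|B_K)-O(\epsilon).\label{prod}
\end{align}
The event $p(A_v|A_J)\le1/M'$ depends only on $A$, and the event
$p(B_v|B_K)\le1/M'$ depends only on $B$. By the hypothesis on binary functions,
Pinsker's inequality and (\ref{light}), they occur together with probability at
least $\xi_v(A_J)\zeta_v(B_K)-3\epsilon$. If the first event occurs and $A_v$ is
not light given $(A_J,B_K)$, then
\[
\log\frac{p(A_v|A_J,B_K)}{p(A_v|A_J)}>\frac1\delta .
\]
The left side has mean $I(A_v;B_K|A_J)$. Its negative part has mean at most $1$,
because $y\log(1/y)\le1$. By Markov's inequality, this case has probability at
most $\delta(I(A_v;B|A_J)+1)$. The same argument applies to $B_v$, and
(\ref{prod}) follows from (\ref{one}).

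Fix $p\in[1/4,3/4]$. Give each slot an independent uniform time in $[0,1]$.
Independently, label it $B$ with probability $p$ and $A$ otherwise. Let $J(\tau)$
and $K(\tau)$ be the sets of slots with time less than $\tau$ and labels $A$ and
$B$, respectively. Abbreviate
\[
\xi=\xi_v(A_{J(\tau)\setminus v}),\qquad\zeta=\zeta_v(B_{K(\tau)\setminus v}).
\]
By the chain rule, adding a new slot $v$ to either $J$ or $K$ decreases
$I(A;B|A_J,B_K)$ by at least $I(A_v;B_v|A_J,B_K)$. Adding the slots in order of
time gives
\[
I(A;B)\ge N\int_0^1\E_v\,
I(A_v;B_v|A_{J(\tau)\setminus v},B_{K(\tau)\setminus v})\,d\tau .
\]
The chain rule also gives
\[
N\int_0^1\E_v\,I(B_v;A|B_{K(\tau)\setminus v})\,d\tau
=\frac1p\,\E\,I(B_{K(1)};A)\le4N,
\]
and the same bound holds with the roles of $A$ and $B$ exchanged. Hence
(\ref{prod}) implies $\int_0^1\E_v[\xi\zeta]\,d\tau\le\frac12+O(\epsilon)$. Now
use the identity $\xi\zeta=\xi+\zeta-1+(1-\xi)(1-\zeta)$. The integrals of
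$\E_v\xi$ and $\E_v\zeta$ are $F_A(1-p)/(1-p)$ and $F_B(p)/p$, so
\begin{align}
\frac{G_A(1-p)}{1-p}+\frac{G_B(p)}p+\int_0^1\E_v[(1-\xi)(1-\zeta)]\,d\tau
=O(\epsilon).\label{slack}
\end{align}
All three terms are nonnegative.

Taking $p=1/4$ and $p=3/4$, and using Step 1, shows that $G_A$ and $G_B$ are
$O(\epsilon)$ on $[0,3/4]$. Integrating (\ref{ode}) then gives
$\int_0^{3/4}(F_B-\eta)=O(\epsilon)$. Since $F_B-\eta$ is nondecreasing,
\begin{align}
F_A(x),\ F_B(x),\ \eta(x)=x-x^2/2+O(\epsilon),\qquad0\le x\le2/3.\label{profile}
\end{align}
By concavity, $\eta'(1/3)$ lies between the difference quotients over the two
adjacent intervals of length $\sqrt\epsilon$. For $K$ of density $1/3$ this gives
\begin{align}
\E_v\,\phi_v(K)=\tfrac13+O(\sqrt\epsilon).\label{mean}
\end{align}

Next take $p=1/3$ and $K=K(1)$, and average also over $\tau$ uniform in
$[1-\sqrt\epsilon,1]$. By (\ref{profile}) and (\ref{slack}), the means of $\xi$,
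$\zeta$ and $(1-\xi)(1-\zeta)$ are $1/3$, $2/3$ and $0$, each up to
$O(\sqrt\epsilon)$. Since
\[
\min\{\zeta,1-\zeta\}\le\xi\zeta+(1-\xi)(1-\zeta)
=\xi+\zeta-1+2(1-\xi)(1-\zeta),
\]
the mean of $\min\{\zeta,1-\zeta\}$ is $O(\sqrt\epsilon)$. Moreover
$\zeta\ge1-\phi_v(K)$, and by (\ref{mean}) the means of these two quantities
differ by $O(\sqrt\epsilon)$. Therefore
\begin{align}
\E_v\min\{\phi_v(K),1-\phi_v(K)\}=O(\sqrt\epsilon).\label{bool}
\end{align}
From now on $K$ has density $1/3$.

\emph{Step 3: Disjoint sets rarely determine the same slot.} Assign each slot
independently to $K$, to $K'$, or to neither, with equal probabilities. Let
$\bar K=K\cup\{v:\phi_v(K)\ge1/2\}$, define $\bar K'$ likewise, and put
$J=\bar K\cap\bar K'$. Then
\[
I(B_K;B_{K'})\ge H(B_J)-H(B_J|B_K)-H(B_J|B_{K'}).
\]
Here $H(B_J)\ge\ell|J|-\Delta_0$. By (\ref{bool}), the two conditional entropies
have mean $O(\sqrt\epsilon)N\ell$. By (\ref{profile}), the left side has mean
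\[
NL\big(2\eta(1/3)-\eta(2/3)\big)=\big(\tfrac29+O(\epsilon)\big)N\ell .
\]
Hence $\E|J|/N\le\frac29+O(\sqrt\epsilon)$. On the other hand, $\phi_v(K)$ and
$\phi_v(K')$ do not depend on the assignment of $v$ itself. Splitting according
to this assignment, and using (\ref{mean}) and (\ref{bool}), we get
\[
\E|J|/N=\tfrac19+\tfrac19+\tfrac13\E_v[\phi_v(K)\phi_v(K')]+O(\sqrt\epsilon).
\]
It follows that
\begin{align}
\E_v[\phi_v(K)\phi_v(K')]=O(\sqrt\epsilon).\label{disj}
\end{align}

\emph{Step 4: Finding the matching.} We follow the spectral approach to
intersecting families \cite{Fr} and prove the required case of the
Friedgut-Kalai-Naor theorem \cite{FKN} directly. Fix $v$, and expand $\phi_v$ in
products of the variables $1\{u\in K\}-\frac13$. Let $\mu_v$ be its mean, $w_v$
the squared norm of its part of degree at least two, and
$e_v=\E[\phi_v(1-\phi_v)]$. Its part of degree one is
\[
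\phi_v^{(1)}=\sum_{u\ne v}\sigma_{uv}\big(1\{u\in K\}-\tfrac13\big),
\]
where
\begin{align}
\sigma_{uv}=\E[\phi_v(K\cup u)-\phi_v(K\setminus u)]
=\frac1L\,\E\,I(B_u;B_v|B_{K\setminus\{u,v\}}).\label{sigma}
\end{align}
Thus $\sigma_{uv}=\sigma_{vu}\in[0,1]$. By Parseval's identity,
\begin{align}
\tfrac29\sum_{u\ne v}\sigma_{uv}^2=\mu_v-\mu_v^2-e_v-w_v\le\tfrac14 .\label{pars}
\end{align}
The indicators of $u\in K$ and $u\in K'$ have correlation $-1/2$. The part of
degree $j$ therefore contributes $(-1/2)^j$ times its squared norm to
$\E[\phi_v(K)\phi_v(K')]$. Hence
\begin{align*}
\E[\phi_v(K)\phi_v(K')]
&\ge\mu_v^2-\tfrac12(\mu_v-\mu_v^2-e_v-w_v)-\tfrac18w_v\\
&=\tfrac32(\mu_v-\tfrac13)^2+\tfrac12(\mu_v-\tfrac13)+\tfrac12e_v+\tfrac38w_v .
\end{align*}
Put $\kappa_v=\big((\mu_v-\frac13)^2+e_v+w_v\big)^{1/2}$, which is at most $1$.
By (\ref{mean}) and (\ref{disj}), $\E_v\kappa_v^2=O(\sqrt\epsilon)$, and so
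$\E_v\kappa_v=O(\epsilon^{1/4})$.

Equation (\ref{pars}) gives $\sum_u\sigma_{uv}^2=1+O(\kappa_v)$. We now compare
third moments. Since $\E\phi_v^2$ and $\E\phi_v^3$ are within $2e_v$ of $\mu_v$,
\[
\E(\phi_v-\mu_v)^3=\tfrac2{27}+O(\kappa_v),\qquad\text{while}\qquad
\E(\phi_v^{(1)})^3=\tfrac2{27}\sum_u\sigma_{uv}^3 .
\]
The two functions are at $L^2$ distance $\sqrt{w_v}$. Both have bounded fourth
moments, the second because it is a sum of independent bounded centered variables
with bounded total variance. Factoring the difference of cubes and applying the
Cauchy-Schwarz inequality shows that their third moments differ by $O(\kappa_v)$.
Thus $\sum_u\sigma_{uv}^3=1+O(\kappa_v)$. Comparing this with the sum of squares
gives
\[
1-\max_u\sigma_{uv}=O(\kappa_v).
\]
Let $\mathcal M$ be the set of pairs $\{u,v\}$ with $\sigma_{uv}>4/5$. It is a
matching, because (\ref{pars}) gives $\sum_u\sigma_{uv}^2\le9/8<2(4/5)^2$. The
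last display implies
\begin{align}
N-2|\mathcal M|=O(\epsilon^{1/4})N,\qquad
\sum_{\{u,v\}\in\mathcal M}(1-\sigma_{uv})=O(\epsilon^{1/4})N.\label{match}
\end{align}

\emph{Step 5: Matched slots carry equal values.} Write $\epsilon'=\epsilon^{1/4}$.
Let $J$ now be the union of the pairs of $\mathcal M$ that meet $K$. Each pair is
included independently with probability $5/9$, so
$\E|J|=(\frac59+O(\epsilon'))N$. By (\ref{sigma}),
$\E[1-\phi_v(K\cup u)]\le1-\sigma_{uv}$. Hence (\ref{profile}) and (\ref{match})
give
\[
\E H(B_J)\le\E H(B_K)+\E\sum_{v\in J\setminus K}H(B_v|B_K)
\le\big(\tfrac59+O(\epsilon')\big)N\ell .
\]
Since $T_J$ is a function of $B_J$, it follows that
\begin{align}
\E\sum_{v\notin J}H(T_v|B_J)\ge\E H(T|B_J)
\ge\big(\tfrac49-O(\epsilon')\big)N\ell .\label{outside}
\end{align}
Thus $\E\sum_{v\notin J}(\ell-H(T_v|B_J))=O(\epsilon')N\ell$. For a pair
$e\in\mathcal M$, the set $J\setminus e$ is independent of the event
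$e\subseteq J$. At the cost of a factor $5/4$, we therefore also have
\begin{align}
\E\sum_{e\subseteq J}\sum_{v\in e}\big(\ell-H(T_v|B_{J\setminus e})\big)
=O(\epsilon')N\ell .\label{inside}
\end{align}

Expand $I(A;B_J)$ by the chain rule, one pair $e\subseteq J$ at a time, and apply
(\ref{two}) to each term. The conditioning variable is a function of
$B_{J\setminus e}$. The losses $1-\xi_j$ are thus controlled by (\ref{fresh}),
and the losses $1-\zeta_j$ by (\ref{inside}). We obtain
\[
\E\,I(A;B_J)\ge\frac5{18}N+\frac59\sum_{\{u,v\}\in\mathcal M}\Pr[B_u\ne B_v]
-O(\epsilon')N .
\]
By (\ref{rest}) and (\ref{outside}), $\E\,I(A;B|B_J)\ge\frac29N-O(\epsilon')N$.
The two left sides add up to $I(A;B)\le(\frac12+\epsilon)N$. Since
$\frac5{18}+\frac29=\frac12$, the lemma follows.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{game}}\label{pgame}
The rounds of the repeated game will be the points of a permutation action. Each
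round has one slot for each generator and one for each inverse. The question of
the second prover includes a random name, and its move lists the names of the
nearby rounds.

\emph{Construction:} Let $\epsilon\in(0,1/100)$ be rational, and put
$\delta=\epsilon^2$ and $\ell_0=\lceil\epsilon^{-3}\rceil$. Let $\Omega'$ be the
set of group elements of length at most $r-1$. A \emph{tag} consists of a
generator and two maps $\Omega'\to\{0,1\}^{\ell_0}$. Choose
$\ell\ge1000/\delta^2$ such that there are at most $2^{\delta\ell}$ tags. Take
$\chi$ from Lemma~\ref{ext} for
\[
\Sigma_1=\{0,1\}^{2\ell},\qquad\Sigma_2=\{0,1\}^{2\ell}\times\{\text{tags}\}.
\]

A move of either prover assigns a string of $2\ell$ bits to each of the $2d$
slots. For a generator $g$, the \emph{own half} of the string is its first half
in slot $g$ and its second half in slot $g^{-1}$. A move of the second prover
also contains a map $\lambda:\Omega\to\{0,1\}^{\ell_0}$. Its value $\lambda(1)$
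at the identity is the \emph{name}. The question of the first prover consists of
its $2d$ own halves. The question of the second prover consists of its $2d$ own
halves and the name.

The slot values of the first prover are its strings. The slot values of the
second prover are its strings together with the following tags:
\begin{align*}
\text{slot }g:&\quad
\big(g,\ (\lambda(w))_{w\in\Omega'},\ (\lambda(gw))_{w\in\Omega'}\big),\\
\text{slot }g^{-1}:&\quad
\big(g,\ (\lambda(g^{-1}w))_{w\in\Omega'},\ (\lambda(w))_{w\in\Omega'}\big).
\end{align*}
The cost is $\infty$ unless $\chi$ equals $1$ on the two values of every slot. In
that case the cost is
\[
\epsilon\big(1-\mathsf D(\{w\in\Omega:\lambda(w)=\lambda(1)\})\big).
\]
We will show that
\begin{align}
\gamma=d+\epsilon\big(1-\val(\mathsf D)+O(d|\Omega|\epsilon^{1/4})\big),
\label{goal}
\end{align}
and then remove the infinite costs.

\emph{Upper bound on $\gamma$:} Fix an action on $[n]$, and play $n$ rounds. For
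each round $i$ and generator $g$, pair slot $(i,g)$ with slot $(ig,g^{-1})$. Each
prover concatenates its own halves for these two slots and uses the resulting
string in both. The second prover lets $\lambda_i(w)$ be the name of round $iw$.
Paired slots then have equal tags, and hence equal values.

Given the names, the $dn$ pairs satisfy $\chi=1$ independently. By
Lemma~\ref{ext}(a), each does so with probability at least $(1-\delta)/2$. For
each $i$, the sets $\{w:\lambda_i(w)=\lambda_i(1)\}$ and $\{w\in\Omega:iw=i\}$
agree except with probability $|\Omega|2^{-\ell_0}$. Apply Jensen's inequality to
the average over names, and take the supremum over actions. This gives
\begin{align}
\gamma\le d\log\frac2{1-\delta}
+\epsilon\min\big\{1,\ 1-\val(\mathsf D)+|\Omega|2^{-\ell_0}\big\},\label{upper}
\end{align}
which implies the upper bound in (\ref{goal}).

\emph{Lower bound on $\gamma$:} Fix $n$ and a distribution that attains the
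minimum in Lemma~\ref{var}. The slot values form a configuration $(A,B)$ on
$N=2dn$ slots, with the own halves as $S_v,T_v$. The slot values determine the
moves, so we identify $(A,B)$ with $(A^n,B^n)$. Also $\Delta_0\le\Delta$. We may
assume that
\[
\Delta+I(A;B)+\bar c\le n(d+\epsilon)\le(\tfrac12+\epsilon)N,
\]
since otherwise the required bound holds for this $n$. By (\ref{half}),
\begin{align}
I(A;B)\ge dn-O(\epsilon^2dn).\label{base}
\end{align}
It remains to bound $\bar c$ from below.

We first remove common randomness. Among all functions $V$ of $B$, choose one that
maximizes $I(V;A)-\epsilon^2H(V)$. Comparison with a constant gives
$H(V)\le N/\epsilon^2$. Splitting one value of $V$ by a binary function $\beta$
of $B$ cannot increase the objective. Hence $I(A;\beta)\le\epsilon^2$ under the
conditional distribution given any value of $V$.

Let $\Delta_V$ and $I_V$ be the values of $\Delta$ and $I(A;B)$ under this
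conditional distribution. Then
\[
\E\Delta_V\le\Delta+2H(V)\le3N/\epsilon^2,\qquad\E I_V\le I(A;B).
\]
Put $\epsilon_V=\epsilon+\Delta_V/(N\ell)+\max\{0,I_V/N-\frac12\}$. Inequality
(\ref{half}) bounds the negative part of $I_V/N-\frac12$ by
$5\delta+2\Delta_V/(N\ell)$. Since $\ell\ge\epsilon^{-4}$, we get
$\E\epsilon_V=O(\epsilon)$. Apply Lemma~\ref{rigid} with parameter $\epsilon_V$
for each value of $V$. By Jensen's inequality we obtain a matching
$\mathcal M_V$, depending only on $V$, with the following property. In
expectation, only $O(\epsilon^{1/4})N$ slots are unmatched or have a $B$-value
different from that of their partner.

We need one more elementary estimate. Suppose that $E_1,\dots,E_h$ are $j$-bit
strings with joint entropy at least $hj-\Delta'$, and that $\pi$ is a fixed
permutation of $[h]$. Then
\begin{align}
\E\,\big|\{i:\pi(i)\ne i,\ E_{\pi(i)}=E_i\}\big|\le2(\Delta'+h)/j .\label{coll}
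\end{align}
Indeed, let $J$ be the set on the left. Given $J$, the equalities along the
cycles of $\pi$ determine at least $|J|/2$ of the strings from the others. The
joint entropy is thus at most $h+j(h-\E|J|/2)$.

Call a pair of $\mathcal M_V$ \emph{proper} if it has the form
$\{(i,g),(i',g^{-1})\}$ for a generator $g$. Two slots with equal $B$-values have
the same generator in their tags. If their pair is not proper, they therefore
have equal own halves. By (\ref{coll}), applied to $(T_v)$ given $V$, the
expected number of such pairs is $O(\epsilon)N$.

For each generator $g$, the proper pairs define a partial injection $i\mapsto i'$
of $[n]$. Extend it to a permutation. We obtain an action on $[n]$ that depends
only on $V$. Call round $i$ \emph{consistent} if each of its slots belongs to a
proper pair with equal $B$-values. The expected number of inconsistent rounds is
$O(d\epsilon^{1/4})n$.

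If $i$ is consistent, equality of tags gives $\lambda_i(gw)=\lambda_{ig}(w)$ for
every $w\in\Omega'$ and every generator or inverse $g$. If $iw$ is consistent for
all $w\in\Omega$, induction on the length of $w$ gives
\[
\lambda_i(w)=\lambda_{iw}(1),\qquad w\in\Omega .
\]
Each map $i\mapsto iw$ is a permutation, so this identity holds for all but
$O(d|\Omega|\epsilon^{1/4})n$ rounds in expectation.

Finally, apply (\ref{coll}) to the names given $V$, once for each permutation
$i\mapsto iw$. The expected number of rounds $i$ for which some $iw\ne i$,
$w\in\Omega$, has the same name as $i$ is at most
$2|\Omega|(3N/\epsilon^2+n)/\ell_0=O(d|\Omega|\epsilon)n$. In all remaining
rounds,
\[
\{w\in\Omega:\lambda_i(w)=\lambda_i(1)\}=\{w\in\Omega:iw=i\}.
\]
For every value of $V$, the action scores at most $\val(\mathsf D)$. Hence
\[
\bar c\ge\epsilon n\big(1-\val(\mathsf D)-O(d|\Omega|\epsilon^{1/4})\big).
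\]
With (\ref{base}) and Lemma~\ref{var}, this proves the lower bound in
(\ref{goal}).

\emph{Finite costs:} Replace each infinite cost by a positive integer $\Lambda$,
and call the new exponent $\gamma_\Lambda$. Clearly $\gamma_\Lambda\le\gamma$.
The weight $2^{-c}$ of each round increases by at most $2^{-\Lambda}$. For any
strategy and any $J\subseteq[n]$, the expected product of the old weights over
$J$ is at most $2^{-\gamma|J|}$, because the questions outside $J$ act as private
randomness. Expanding the product over all rounds gives
$2^{-\gamma_\Lambda}\le2^{-\gamma}+2^{-\Lambda}$. By (\ref{upper}),
$\gamma\le2d+1$. We can therefore compute $\Lambda$ such that
$\gamma-\gamma_\Lambda\le\epsilon^2$, and (\ref{goal}) then holds for
$\gamma_\Lambda$.

The constant in (\ref{goal}) is absolute. Choosing $\epsilon$ to be a
sufficiently small fixed rational multiple of $(\min\{\theta,1\}/(d|\Omega|))^4$
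proves the theorem.

\subsection{Proof of Theorems \ref{main} and \ref{bc}}\label{pmain}
Giving $X_2$ to Receiver 2 cannot reduce capacity, so the sum capacity is at most
$C_0$ by \cite[Theorem 3]{LMGS}. When $Y_2=f(X_2)$, the right side of (\ref{in2})
equals
\[
\min\{H(Y_2|V)+I(V;Y_1),\ H(Y_2)\}.
\]
Replacing $Y_2$ by $X_2$ increases each term by at most $\log m$ and leaves
(\ref{in1}) unchanged. This proves Theorem~\ref{main}(a).

Suppose that an algorithm as in Theorem~\ref{main}(b) exists. Given a test and
$\theta$, construct the game of Theorem~\ref{game} and its cognitive ZIC with
$\rho\le\epsilon\theta$. This channel has rational transition probabilities, and
$m\ge2$. Regard $j$ uses of it as one use of a new channel. The new channel has
one deterministic component, with parameter $m^j$, and sum capacity $jC_{\rm Z}$.
Search for a $j$ with $\psi(m^j)/j\le\epsilon\theta$, and run the algorithm on
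the new channel. We obtain $C_{\rm Z}$ to within $\epsilon\theta$.
Theorems~\ref{conv} and \ref{ach} then give $\gamma$ to within
$O(\epsilon\theta)$, and Theorem~\ref{game} gives $\val(\mathsf D)$ to within
$O(\theta)$. This contradicts the undecidability of the sofic value.

Theorem~\ref{bc} follows in the same way from the broadcast channel of the game,
whose $j$-fold product has $|\mathcal X|^j$ inputs.

\subsection{Proof of Theorem \ref{gap}}\label{pgap}
We use a game of the type introduced in \cite{FV}. Take $\chi$ from
Lemma~\ref{ext} with $\Sigma_1=\Sigma_2=\{0,1\}^{2\ell}$. A move is a string of
$2\ell$ bits together with a bit that says which half is the question. The cost
is $0$ if $\chi$ equals $1$ on the two strings, and is
$\Lambda=\lceil\log(2/\delta)\rceil$ otherwise. In two rounds, each prover can
use the concatenation of its two questions both times. Hence
$\omega_2\ge(1-\delta)/2$, and Theorem~\ref{ach} gives
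$C_{\rm Z}\ge C_*-\frac12-O(\delta)$.

Now take any distribution in (\ref{in1})--(\ref{in2}), and put
$x=2\ell-H(S|V)-H(T|V)\ge0$. Let $\alpha$ and $\beta$ indicate that the two
strings are light given $V$. The argument for (\ref{light}), allowing one more
bit for the choice of half, gives $\E[\alpha\beta]\ge1-x/\ell-O(\delta)$. The
function $g=1+\alpha\beta\chi+\delta$ satisfies $\log g\ge\alpha\beta-c$. By
(\ref{dv}) and Lemma~\ref{ext}(a),
\begin{align}
I(A;B|V)+\bar c\ge1-x/\ell-O(\delta).\label{single}
\end{align}
Bound the minimum in (\ref{in2}) by the average of its two terms. This gives
\[
R_1+R_2\le\tfrac12\big[I(U;Y_1|V)+I(U,V;Y_1)\big]-I(U;B|V)
+\tfrac12\big[H(T|V)+H(T)\big].
\]
Apply (\ref{key1}) with $n=1$, once conditionally on $V$ and once to the pair
$(U,V)$. Since $H(A|U,V)+I(U;B|V)\ge I(A;B|V)$, we obtain
\[
R_1+R_2\le C_*+\rho-x/2-I(A;B|V)-\bar c\le C_*-1+\rho+O(\delta),
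\]
where the last step uses (\ref{single}) and $\ell\ge2$. Taking $\delta$ and
$\rho$ small proves the first claim.

Marton's sum rate is the maximum of
\[
\min\{I(V;Y_1),I(V;Y_2)\}+I(U;Y_1|V)+I(U';Y_2|V)-I(U;U'|V).
\]
Bound the minimum by the average as before, apply (\ref{key1}) and (\ref{key2}),
and use
\[
H(A|U,V)+H(B|U',V)+I(U;U'|V)\ge I(A;B|V).
\]
The result is at most $C_*+\log q-1+\rho+O(\delta)$. Theorem~\ref{ach} gives
$C_{\rm BC}\ge C_*+\log q-\frac12-O(\delta)$, which proves the second claim.

\end{document}
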